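\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\GH}{\mathrm{GH}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Finite homogeneous spaces and spheres]{Finite homogeneous spaces stay uniformly far from spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

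\begin{document}

\begin{abstract}
Gelander proved that a round sphere $S^n$ with $n\geq2$ is not a Gromov--Hausdorff limit of finite homogeneous metric spaces. Benjamini asked whether the distance from $S^n$ to such spaces is bounded below independently of $n$. We show that it is. More precisely, if a finite group acts isometrically on a space within distance $\epsilon$ of $S^n$, then every orbit misses a ball of radius $\pi/2-O(1/\sqrt{\log\min\{n,1/\epsilon\}})$. The proof linearizes the action on average, and reduces the problem to the width of an orbit of a finite subgroup of $\mathrm O(m)$ along subspaces of dimension proportional to $m$. We show that for every $q\leq m$, an orbit of unit vectors has projection $O(1/\sqrt{\log(2m/q)})$ on some subspace of dimension $q$. This was conjectured by Sah, Sawhney and Zhao, who proved it for $q\leq m/(\log m)^{O(1)}$. The group theory behind it is a reduction to primitive linear groups. The same reduction shows that a quotient of $S^n$ by a finite group of isometries has diameter at least $\pi/2-O(\log n/\sqrt n)$, which is sharp up to the logarithm.
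\end{abstract}

\maketitle

\section{Introduction}

\subsection{Finite homogeneous spaces}

A metric space is \emph{homogeneous} if its isometry group acts transitively on it. Finite examples include vertex-transitive graphs with a rescaled path metric, and orbits of finite groups of orthogonal matrices. Regular polygons converge to a circle, and we are concerned with how well finite homogeneous spaces can imitate spheres of higher dimension.

We give the unit sphere $S^n\subseteq\R^{n+1}$ its angular metric $\angle$. A \emph{correspondence} between metric spaces $X$ and $Y$ is a subset of $X\times Y$ that projects onto both factors. Its \emph{distortion} is the supremum of $|d_X(x,x')-d_Y(y,y')|$ over its elements $(x,y)$ and $(x',y')$. The \emph{Gromov--Hausdorff distance} $d_\GH(X,Y)$ is half the infimum of these distortions. Put
\[
    \delta_n=\inf\{d_\GH(X,S^n)\mid X\text{ finite and homogeneous}\}.
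\]
Then $\delta_1=0$. We also have $\delta_n\leq\pi/4$ for every $n$, as one sees by cutting the sphere into small pieces and matching them with points at mutual distance $\pi/2$.

Gelander \cite{Gel13} proved that a compact connected manifold that is a limit of finite homogeneous spaces must be a torus. This extends a theorem of Turing \cite{Tur38} on Lie groups, and it is related to the work of Benjamini, Finucane and Tessera \cite{BFT17} on scaling limits of vertex-transitive graphs. In particular,
\begin{equation}\label{eq:gelander}
    \delta_n>0\quad\text{for every }n\geq2 .
\end{equation}
This says nothing about what happens as the dimension grows.

\begin{question}[Benjamini \cite{Ben26}]\label{q:ben}
Is there $c>0$ such that $\delta_n\geq c$ for all $n\geq2$?
\end{question}

Benjamini's own approach gives a lower bound that depends on $n$. An isometry of $X$ induces an approximate isometry of $S^n$. He replaces these by orthogonal maps using a stability theorem of Cuesta, corrects them to a representation using a theorem of Kazhdan \cite{Kaz82}, and then applies a theorem of Green \cite{Gre20} on orbits of finite linear groups. The dimension enters in the first step, and this is a real phenomenon. Matou\v skov\'a \cite{Mat02} and Kalton \cite{Kal03} showed that in high dimension an approximate isometry of a ball can be far from every isometry. We nevertheless answer Question~\ref{q:ben} positively.

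\begin{theorem}\label{thm:gap}
There is an absolute constant $c>0$ such that
\[
    d_\GH(X,S^n)\geq c
\]
for every $n\geq2$ and every finite homogeneous metric space $X$.
\end{theorem}

\subsection{Finite groups acting on approximate spheres}

Theorem~\ref{thm:gap} comes from a stronger statement. A finite group acting on a space close to $S^n$ does not merely fail to be transitive. Each of its orbits misses almost a whole hemisphere.\footnote{All implied constants are absolute, and logarithms are natural unless a base is shown.}

\begin{theorem}\label{thm:orbit}
Let $n\geq2$ and $0<\epsilon\leq1/2$. Let $Y$ be a metric space with $d_\GH(Y,S^n)<\epsilon$, and let $G$ be a finite group of isometries of $Y$. Then for every $x\in Y$ there is $z\in Y$ such that
\[
    d_Y(z,gx)\geq\frac\pi2-O\left(\frac1{\sqrt{\log\min\{n,1/\epsilon\}}}\right)
    \quad\text{for all }g\in G .
\]
\end{theorem}

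For $Y=S^n$ this is Green's theorem \cite{Gre20}, and his examples show that the dependence on $n$ is optimal. The new feature is that $\epsilon$ need not be small in terms of $n$.

\subsection{The width of an orbit}

Green's theorem says that an orbit of a finite linear group has small projection on some line. We need the same for a subspace whose dimension is a fixed fraction of the whole. Write $P_U$ for the orthogonal projection onto a subspace $U$.

\begin{theorem}\label{thm:width}
Let $V$ be $\R^m$ or $\C^m$, let $G$ be a finite group of linear isometries of $V$, and let $v\in V$ be a unit vector. For every $1\leq q\leq m$ there is a subspace $U\leq V$ of dimension $q$ such that
\[
    \|P_Ugv\|=O\left(\frac1{\sqrt{\log(2m/q)}}\right)\quad\text{for all }g\in G .
\]
\end{theorem}

Sah, Sawhney and Zhao \cite{SSZ23} proved this for $q\leq m/(\log 3m)^C$, with $C$ an absolute constant. They showed that the bound is best possible, and they conjectured that it holds for all $q$. We know of no earlier proof in the remaining range, which is the one that Theorem~\ref{thm:gap} requires.

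Gorodski, Lange, Lytchak and Mendes \cite{GLLM23} showed that the quotients of spheres by nontransitive closed groups of isometries have diameter bounded away from $0$, in all dimensions at least $2$. For finite groups, Green's theorem gives diameter at least $\pi/2-O(1/\sqrt{\log n})$. Our group-theoretic input improves this error term considerably.

\begin{theorem}\label{thm:diam}
Let $n\geq2$. Every finite group $G\leq\mathrm O(n+1)$ satisfies
\[
    \diam(S^n/G)\geq\frac\pi2-O\left(\frac{\log n}{\sqrt n}\right).
\]
\end{theorem}

For the group of signed permutation matrices the diameter is $\arccos(1/\sqrt{n+1})$, so only the logarithm could be removed.

\subsection{The two steps of the proof}

\subsubsection*{Reduction to primitive groups}
The group theory follows Jezernik's count of small representations \cite{Jez26}. He writes an irreducible representation of degree $m$ as induced from a primitive one of degree $b$ on a subgroup of index $r$, and plays $r$ and $b$ against each other through $rb=m$. Building on Collins \cite{Col08}, his estimates show that a primitive group has order $\exp(O(\log^2b))$ modulo scalars and alternating components.

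We use the same trade-off. When $r$ is large, we look only at how the group permutes the $r$ blocks. When $r$ is small, a single block is large enough to contain $U$. There, either the primitive group is so small that a random subspace works, or it has a large alternating component, which supplies a new set of blocks. Reduction to primitive groups is also the basis of \cite{Gre20,SSZ23}. What lets us reach all $q$ is an estimate for permuted blocks that does not depend on their dimension (Lemma~\ref{lem:rows}). This step relies on the classification of finite simple groups.

\subsubsection*{Linearization on average}
We make no attempt to approximate the action on $Y$ uniformly by a linear one. We embed $Y$ equivariantly in a Euclidean space of large dimension, and we find an invariant subspace $W$ of dimension about $n$ that is close to \emph{most} points of $Y$. The following example indicates why this is not yet enough.

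\begin{example}
Let $u$ and $u'$ be independent random points of $S^n$. With high probability, their lists of absolute values of coordinates are $o(1)$ apart once sorted. So a single orbit of the signed permutation group passes close to most points of the sphere. What distinguishes this orbit from the sphere is that it stays far from the span of the first $\eta n$ coordinates, for small $\eta>0$.
\end{example}

We therefore show that \emph{every} subspace of $W$ of dimension $\eta n$ is close to some point of $Y$, once $\epsilon$ is small in terms of $\eta$ (Proposition~\ref{prop:linear}). Theorem~\ref{thm:width} provides such a subspace that is nearly orthogonal to a given orbit, and Theorem~\ref{thm:orbit} follows.

\subsection{Reader's guide}

Section~\ref{sec:primitive} collects what we need about primitive groups and proves Theorem~\ref{thm:diam}. Section~\ref{sec:width} proves Theorem~\ref{thm:width}. Section~\ref{sec:linear} contains the linearization, which uses no group theory, and ends with the proofs of Theorems~\ref{thm:orbit} and~\ref{thm:gap}.

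\subsection{AI disclosure}

The proofs and the text of this paper were produced by Claude, a language model made by Anthropic.

\section{Primitive linear groups}\label{sec:primitive}

In this section we state the results that we quote, and draw two consequences from them. The first is a dichotomy for primitive groups. The second is the existence of a line with few translates, which gives Theorem~\ref{thm:diam}.

\subsection{Standard facts}

We write $\sigma$ for the uniform probability measure on a sphere. We view a vector of $\C^r\otimes\C^b$ as a list of $r$ vectors of $\C^b$, its \emph{rows}. A finite linear group is \emph{primitive} if it permutes the summands of no nontrivial direct sum decomposition. Its \emph{components} are its subnormal quasisimple subgroups. We write $\Std_k\leq\C^k$ for the space of vectors with coordinate sum $0$.

\begin{itemize}
\item[(L)] \emph{Concentration of measure} \cite[Ch.~5]{Led01}. If $\psi$ is a real $\lambda$-Lipschitz function on the unit sphere of $\R^N$, with $N\geq2$, then for $s>0$
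\[
    \sigma\left\{\psi\geq\textstyle\int\psi\,d\sigma+s\right\}\leq\exp\left(-Ns^2/(4\lambda^2)\right).
\]

\item[(C)] \emph{Clifford theory.} Let $G\leq\mathrm U(m)$ be finite and irreducible. There are a unitary identification $\C^m=\C^r\otimes\C^b$ and a finite primitive group $\Gamma\leq\mathrm U(b)$ such that each element of $G$ permutes the rows and applies an element of $\Gamma$ to each of them. The stabilizer of the first row has index $r$ and acts on that row as $\Gamma$. See for instance \cite[Sec.~2]{Gre20}.

\item[(P)] \emph{The size of a primitive group} \cite[Lems.~3.2, 3.7, 3.12]{Jez26}, based on \cite{Col08}. Let $b\geq2$, and let $\Gamma\leq\GL_b(\C)$ be finite and primitive, with centre $Z$. Let $E_1,\dots,E_s$ be those components for which $E_j/Z(E_j)$ is an alternating group $\Alt(k_j)$, and let $E$ be their product. Then $E$ acts by a multiple of a tensor product of faithful irreducible representations of the $E_j$. Their degrees $m_j\geq2$ satisfy $\prod_jm_j\leq b$, and
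\[
    |\Gamma:ZE|\leq\exp(O(\log^2b)).
\]

\item[(A)] \emph{Small representations of alternating groups} \cite{Ras77,Wag77}. For all large $k$, the only nontrivial irreducible projective representation of $\Alt(k)$ over $\C$ of degree less than $k(k-3)/2$ is $\Std_k$.
\end{itemize}

Let us explain how the bound in (P) is read off from the cited lemmas. They show that the generalized Fitting subgroup has index $\exp(O(\log^2b))$. Modulo $Z$, this subgroup is the direct product of an abelian group of order at most $b^2$ and the simple quotients of the components. A non-alternating component acting in degree $t$ contributes $\exp(O(\log^2t))$, and these degrees multiply to at most $b$.

Note that $s\leq\log_2b$, and that $k_j=O(m_j)$ by (A). We also record a consequence of (L). If $R$ is a uniformly random $q$-dimensional subspace of $\C^s$ and $\xi$ is a fixed unit vector, then
\begin{equation}\label{eq:random}
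    \mathbf P\left(\|P_R\xi\|\geq\sqrt{q/s}+\tau\right)\leq\exp(-s\tau^2/2)\quad\text{for all }\tau>0.
\end{equation}

\subsection{A dichotomy}

The following is a variant of \cite[Prop.~4.2]{Gre20}.

\begin{proposition}\label{prop:dichotomy}
Let $\Gamma\leq\mathrm U(b)$ be finite and primitive, with centre $Z$. Then one of the following holds.
\begin{enumerate}
\item $|\Gamma:Z|\leq\exp(O(b^{3/4}))$.
\item There is a unitary identification $\C^b=\Std_k\otimes\C^t$ with $k>b^{2/3}$, under which every element of $\Gamma$ has the form $\pi\otimes\rho$ with $\pi\in\Sym(k)$ and $\rho\in\mathrm U(t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For bounded $b$, the first case holds by (P), since $k_j=O(b)$. So let $b$ be large. If $k_j\leq b^{2/3}$ for all $j$, then
\[
    \log|\Gamma:Z|\leq O(\log^2b)+\sum_j\log k_j!=O(b^{2/3}\log^2b),
\]
and the first case holds again.

Otherwise some $k=k_j$ exceeds $b^{2/3}$. There is only one such $j$, because any such component has degree at least $k_j-1$ and the degrees multiply to at most $b$. Hence $E_j$ is normal in $\Gamma$. As $m_j\leq b<k(k-3)/2$, fact (A) shows that $E_j=\Alt(k)$ and that $\C^b=\Std_k\otimes\C^t$ as an $E_j$-module. An element $\gamma\in\Gamma$ acts on $\Alt(k)$ as conjugation by some $\pi\in\Sym(k)$. Then $\gamma(\pi\otimes1)^{-1}$ is unitary and centralizes $E_j$, so it equals $1\otimes\rho$ with $\rho\in\mathrm U(t)$ by Schur's lemma.
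\end{proof}

\subsection{A line with few translates}

Alternating components can be very large, but they always almost fix a line.

\begin{lemma}\label{lem:halving}
Let $E\leq\GL_D(\C)$ be a finite group whose image in $\PGL_D(\C)$ is a quotient of $\Alt(k)$. Then some line in $\C^D$ has at most $k^{10\log_2D}$ translates under $E$.
\end{lemma}

\begin{proof}
We use induction on $D$. The claim is clear if the image is trivial, so assume that it is not. Then $D\geq2$. If $k<10$, any line will do, since $|\Alt(k)|\leq k^{10}$.

Let $k\geq10$, so that the image is $\Alt(k)$. Let $A$ and $B$ be the preimages in $E$ of $\Alt(5)$ and $\Alt(k-5)$, acting on complementary sets of points. Commutators between $A$ and $B$ are scalars, so they define a bimultiplicative map on $\Alt(5)\times\Alt(k-5)$. This map is trivial because $\Alt(5)$ is perfect. So $A$ and $B$ commute.

Since $A$ is nonabelian, it has an irreducible constituent $\alpha$ of degree at least $2$. The $B$-module $\Hom_A(\alpha,\C^D)$ has dimension at most $D/2$, and evaluation at a nonzero vector of $\alpha$ embeds it in $\C^D$. By induction it contains a line with at most $k^{10\log_2D-10}$ translates under $B$. As $|E:B|\leq k^5$, the claim follows.
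\end{proof}

\begin{proposition}\label{prop:line}
For $m\geq2$ and every finite group $G\leq\mathrm U(m)$, some line in $\C^m$ has at most $\exp(O(\log^2m))$ translates under $G$.
\end{proposition}

\begin{proof}
Passing to an irreducible constituent and applying (C), we may assume that $G$ is primitive, at the cost of a factor $r\leq m$. We may also assume that its degree $b\leq m$ is at least $2$. In the notation of (P), apply Lemma~\ref{lem:halving} to each $E_j$ in degree $m_j$. The tensor product of the resulting lines has at most
\[
    \prod_jk_j^{10\log_2m_j}\leq\exp(O(\log^2b))
\]
translates under $E$, since $k_j=O(b)$ and $\prod_jm_j\leq b$. The centre fixes every line, and $|G:ZE|\leq\exp(O(\log^2b))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
Let $\xi\in\C^{n+1}$ be a unit vector spanning the line of Proposition~\ref{prop:line}. The function $x\mapsto|\langle x,g\xi\rangle|$ on $S^n$ is $1$-Lipschitz, has mean at most $(n+1)^{-1/2}$, and depends only on the line through $g\xi$. By (L) and a union bound over $\exp(O(\log^2n))$ lines, some $x\in S^n$ satisfies $|\langle x,g\xi\rangle|=O(\log n/\sqrt n)$ for all $g\in G$.

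The real or the imaginary part of $\xi$ has norm at least $1/\sqrt2$. Normalizing it gives $z\in S^n$ with $|\langle x,gz\rangle|\leq\sqrt2\,|\langle x,g\xi\rangle|$ for all $g$. So the orbits of $x$ and $z$ are at the required distance.
\end{proof}

\section{The width of an orbit}\label{sec:width}

In this section we prove Theorem~\ref{thm:width}. We treat permuted blocks first, then irreducible groups, and finally the general case.

\subsection{Permuted blocks}

Let $a_1\geq\dots\geq a_r\geq0$. We say that $x\in\C^r\otimes\C^b$ is \emph{dominated} by $a$ if, for each $l$, its $l$th largest row norm is at most $a_l$. The subspace in the next lemma lives at a well-chosen dyadic scale, an idea taken from \cite{Gre20}.

\begin{lemma}\label{lem:rows}
Let $1\leq q\leq r$, and let $a_1\geq\dots\geq a_r\geq0$ satisfy $\sum_la_l^2\leq1$. There is a subspace $R\leq\C^r$ of dimension $q$ such that
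\[
    \|(P_R\otimes1)x\|=O\left(\frac1{\sqrt{\log(2r/q)}}\right)
\]
for every $b$ and every $x\in\C^r\otimes\C^b$ dominated by $a$.
\end{lemma}

\begin{proof}
We may assume that $r/q$ is large. Let $s=2^j$ with $\sqrt{qr}\leq s\leq r$, and view $\C^s$ as the span of the first $s$ coordinates. For $I\subseteq\{1,\dots,s\}$, write $P_I$ for the coordinate projection. We claim that some $q$-dimensional $R_j\leq\C^s$ satisfies
\begin{equation}\label{eq:rip}
    \|P_{R_j}P_I\|^2=O\left(\frac{q+p\log(es/p)}s\right)
    \quad\text{whenever }|I|\leq p,\ 1\leq p\leq s .
\end{equation}
This is the usual restricted isometry estimate, compare \cite{BDDW08}. Indeed, there are at most $(es/p)^p$ sets $I$ of size $p$, and the unit sphere of $\C^I$ has a $\frac12$-net of size at most $25^p$. The operator norm is at most twice the maximum over the net. Apply \eqref{eq:random} with $\tau^2=Cp\log(es/p)/s$ for a large constant $C$. A random subspace then violates \eqref{eq:rip} for a given $p$ with probability at most $4^{-p}$, and these probabilities sum to less than $1$.

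The operator $P_{R_j}P_I\otimes1$ has the same norm as $P_{R_j}P_I$, whatever $b$ is. Let $x$ be dominated by $a$, and rank its $r$ rows by decreasing norm. For $1\leq i\leq\log_2r$ put
\[
    w_i=\Big(\sum_{2^{i-1}<l\leq2^i}a_l^2\Big)^{1/2}.
\]
Only the first $s$ rows of $x$ affect $(P_{R_j}\otimes1)x$. We split them into groups according to rank.
\begin{itemize}
\item The rows of rank at most $q$ contribute $O((q/s)^{1/3})$, by \eqref{eq:rip} with $p=q$.
\item For $q<2^i\leq s$, the remaining rows with rank in $(2^{i-1},2^i]$ have total norm at most $w_i$. They contribute $O(2^{-(j-i)/3}w_i)$, by \eqref{eq:rip} with $p=2^i$.
\item There are at most $s$ rows of rank greater than $s$ among the first $s$. They have total norm at most $\sqrt s\,a_s\leq\sqrt2\,w_j$.
\end{itemize}
Since $q/s\leq(q/r)^{1/2}$, we obtain
\[
    \|(P_{R_j}\otimes1)x\|=O\left((q/r)^{1/6}+c_j\right),
    \qquad\text{where }c_j=\sum_{i\leq j}2^{-(j-i)/3}w_i .
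\]
The numbers $c_j$ do not depend on $x$. As $\sum_iw_i^2\leq1$, Young's convolution inequality gives $\sum_jc_j^2=O(1)$. There are at least $\frac12\log_2(r/q)-1$ admissible values of $j$, so one of them has $c_j^2=O(1/\log(r/q))$. Take $R=R_j$ for this $j$.
\end{proof}

\subsection{Irreducible groups}

\begin{proposition}\label{prop:irreducible}
Let $G\leq\mathrm U(m)$ be finite and irreducible, let $v$ be a unit vector, and let $2\leq\lambda\leq m$. There is a subspace $U$ of dimension at least $m/\lambda$ with $\|P_Ugv\|=O(1/\sqrt{\log\lambda})$ for all $g\in G$.
\end{proposition}

\begin{proof}
We may assume that $\lambda$ is large. Put $\nu=\sqrt\lambda$, and let $r$, $b$ and $\Gamma$ be as in (C). Let $v_1,\dots,v_r\in\C^b$ be the rows of $v$.

\emph{Many blocks.} Suppose that $r\geq\nu$. Every $gv$ is dominated by the decreasing rearrangement of the norms $\|v_i\|$. Apply Lemma~\ref{lem:rows} with $q=\lceil r/\nu\rceil\leq2r/\nu$, and take $U=R\otimes\C^b$. Its dimension is at least $m/\nu$.

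Suppose from now on that $r<\nu$. Then $b>\nu$ and $b/\nu>m/\lambda$. The first row of $gv$ always lies in one of the orbits $\Gamma v_i$. So it suffices to find $U\leq\C^b$ of dimension at least $b/\nu$ on which all these orbits have projection $O(1/\sqrt{\log\nu})$, and to place it in the first row. We distinguish the two cases of Proposition~\ref{prop:dichotomy}.

\emph{A small primitive group.} In the first case, the orbits $\Gamma v_i$ lie on at most $r|\Gamma:Z|\leq\exp(O(b^{3/4}))$ complex lines. Let $U$ be a random subspace of dimension $\lceil b/\nu\rceil$. By \eqref{eq:random} and a union bound, with positive probability all the projections have norm
\[
    O(\nu^{-1/2}+b^{-1/8})=O(\nu^{-1/8}).
\]

\emph{A large alternating component.} In the second case, we have $\C^b=\Std_k\otimes\C^t\leq\C^k\otimes\C^t$ with $k>\nu^{2/3}$, and $\Gamma$ preserves the multiset of the $k$ row norms of any vector. Let $a_{il}$ be the $l$th largest row norm of $v_i$ in this decomposition, and put $a_l=(\sum_ia_{il}^2)^{1/2}$. Then $a$ is nonincreasing, $\sum_la_l^2=1$, and every vector of every $\Gamma v_i$ is dominated by $a$.

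Apply Lemma~\ref{lem:rows} in $\C^k$ with $q=\lceil k/\nu\rceil+1\leq3k\nu^{-2/3}$, and take $U=(R\cap\Std_k)\otimes\C^t$. This subspace has dimension at least $(q-1)t\geq b/\nu$. It lies in $R\otimes\C^t$, so the projections have norm $O(1/\sqrt{\log\nu})$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
We may assume that $m/q$ is large. It is enough to find a subspace of dimension at least $q$, since projections only shrink on passing to a smaller one.

Let first $V=\C^m$, and put $\lambda=\sqrt{m/q}$. Write $V$ as an orthogonal sum of irreducible subspaces $V_j$, and let $v_j$ be the components of $v$.

Suppose that the $V_j$ of dimension at least $\lambda$ have total dimension at least $m/2$. Proposition~\ref{prop:irreducible} gives a subspace $U_j$ in each of them. Their sum $U$ has dimension at least $m/(2\lambda)\geq q$, and
\[
    \|P_Ugv\|^2=\sum_j\|P_{U_j}gv_j\|^2=O(1/\log\lambda)\sum_j\|v_j\|^2=O(1/\log\lambda).
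\]

Otherwise the $V_j$ of dimension less than $\lambda$ have total dimension more than $m/2$. Collect them greedily into invariant subspaces of dimension between $q$ and $q+\lambda\leq2q\lambda$. We obtain at least $(m/2-q)/(2q\lambda)\geq\lambda/5$ mutually orthogonal ones. One of them, say $U$, satisfies $\|P_Uv\|^2\leq5/\lambda$, and $\|P_Ugv\|=\|P_Uv\|$ for all $g$ by invariance.

Now let $V=\R^m$. The complex case gives a subspace $U'\leq\C^m$ of dimension $2q$. The real part $A$ of the matrix $P_{U'}$ is the average of $P_{U'}$ and its complex conjugate. So $A$ is symmetric, with eigenvalues in $[0,1]$, trace $2q$ and rank at most $4q$. Hence at least $q$ of its eigenvalues are at least $1/4$. Let $U\leq\R^m$ be spanned by the corresponding eigenvectors. Then $\|P_Ux\|^2\leq4\langle Ax,x\rangle=4\|P_{U'}x\|^2$ for every real $x$.
\end{proof}

\section{Approximate spheres}\label{sec:linear}

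In this section we pass from an action on an approximate sphere to a linear action. A map between metric spaces is an \emph{$\eta$-isometry} if it changes distances by at most $\eta$, and every point of the target is within $\eta$ of its image. If $d_\GH(Y,S^n)<\epsilon$, then a correspondence of distortion less than $2\epsilon$ gives a $2\epsilon$-isometry $Y\to S^n$.

Put $N=n+1$ and $S=S^n$. Until Section~\ref{sub:conclusion}, we fix a finite group $G$ of isometries of $Y$ and a $\delta^4$-isometry $f\colon Y\to S$, where $\delta$ is below a small absolute constant and $\delta^2N\geq1$.

\begin{proposition}\label{prop:linear}
There are a finite-dimensional orthogonal representation $H$ of $G$, an equivariant map $F$ from $Y$ to the unit sphere of $H$, and an invariant subspace $W\leq H$ with the following properties.
\begin{enumerate}
\item $|\langle F(y),F(y')\rangle-\cos d_Y(y,y')|\leq\delta^4$ for all $y,y'\in Y$.
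\item $N/2\leq\dim W\leq2N$.
\item For every subspace $U\leq W$ of dimension $q$ with $1\leq q\leq N$, there is $z\in Y$ with $\dist(F(z),U)=O(\delta\sqrt{N/q})$.
\end{enumerate}
\end{proposition}

The next four subsections prove this proposition.

\subsection{An equivariant embedding}

Let $H$ be the orthogonal sum of copies of $\R^N$ indexed by $G$, with the action $(h\xi)_g=\xi_{h^{-1}g}$. Define
\[
    F(y)=|G|^{-1/2}\left(f(g^{-1}y)\right)_{g\in G}.
\]
This is an equivariant map to the unit sphere of $H$. For each $g$, the angle between $f(g^{-1}y)$ and $f(g^{-1}y')$ is within $\delta^4$ of $d_Y(y,y')$, and hence within $2\delta^4$ of the angle between $f(y)$ and $f(y')$. Averaging over $g$ gives part (1) of the proposition, and also
\begin{equation}\label{eq:F}
    \|F(y)-F(y')\|\leq\|f(y)-f(y')\|+2\delta^4 .
\end{equation}

By compactness, some finite subset of $Y$ has $2\delta^4$-dense image in $S$. Order this subset, and for $u\in S$ let $y_u$ be its first element with $\angle(f(y_u),u)\leq2\delta^4$. The map $u\mapsto y_u$ is measurable and takes finitely many values.

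\begin{lemma}\label{lem:lipschitz}
There is a $(1+2\delta^2)$-Lipschitz map $\Phi\colon S\to H$ such that
\begin{equation}\label{eq:close}
    \|\Phi(f(y))-F(y)\|=O(\delta^2)\quad\text{and}\quad\|\Phi(u)-F(y_u)\|=O(\delta^2)
\end{equation}
for all $y\in Y$ and $u\in S$. Moreover,
\begin{equation}\label{eq:gram}
    \langle\Phi(u),\Phi(u')\rangle=\langle u,u'\rangle+O(\delta^2)\quad\text{for all }u,u'\in S .
\end{equation}
\end{lemma}

\begin{proof}
Take a maximal $\delta^2$-separated subset of $f(Y)$ in the Euclidean metric, and choose a preimage $y$ of each of its points. By \eqref{eq:F}, the map $f(y)\mapsto F(y)$ on this subset is $(1+2\delta^2)$-Lipschitz. By Kirszbraun's theorem, a Lipschitz map between subsets of Euclidean spaces extends to the whole space with the same constant. Let $\Phi$ be such an extension, restricted to $S$.

Every $f(y)$ is within $\delta^2$ of the subset, so \eqref{eq:F} gives the first estimate in \eqref{eq:close}. The second follows by taking $y=y_u$. Finally, $d_Y(y_u,y_{u'})=\angle(u,u')+O(\delta^4)$, so \eqref{eq:gram} follows from part (1) of the proposition.
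\end{proof}

\subsection{Linearity on average}

The map $\Phi$ almost attains equality in the Poincar\'e inequality of the sphere. A standard argument then shows that it is close to a linear map in $L^2$.

\begin{lemma}\label{lem:average}
There is a linear isometry $J\colon\R^N\to H$ with
\[
    \int_S\|\Phi(u)-Ju\|^2\,d\sigma(u)=O(\delta^2).
\]
\end{lemma}

\begin{proof}
Expand $\Phi$ in spherical harmonics. Let $e_0$, $e_1$ and $e_2$ be the squared $L^2$ norms of its parts of degree $0$, of degree $1$ and of degree at least $2$. Integrating \eqref{eq:gram} over $S\times S$ and over the diagonal gives
\[
    e_0=O(\delta^2)\quad\text{and}\quad e_0+e_1+e_2=1+O(\delta^2).
\]
The Laplacian has eigenvalue $N-1$ in degree $1$, and eigenvalues at least $2N$ in higher degrees. The derivative of $\Phi$ exists almost everywhere and has operator norm at most $1+2\delta^2$ on a tangent space of dimension $N-1$. So the Dirichlet energy of $\Phi$ is at most $(N-1)(1+2\delta^2)^2$, and $e_1+2e_2\leq1+O(\delta^2)$. It follows that $e_2=O(\delta^2)$ and $e_1=1+O(\delta^2)$.

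The part of degree $1$ is a linear map $L\colon\R^N\to H$. Its singular values $s_1,\dots,s_N$ satisfy $\sum_is_i^2=Ne_1$. For a unit vector $h\in H$, the scalar function $\langle\Phi,h\rangle$ has Dirichlet energy at most $(1+2\delta^2)^2$. Its part of degree $1$ has energy $(N-1)\|L^*h\|^2/N$. Since $1/N\leq\delta^2$, we get $s_i\leq1+O(\delta^2)$ for all $i$. Therefore
\[
    \sum_is_i\geq\frac{Ne_1}{\max_is_i}\geq N-O(\delta^2N),
    \quad\text{and so}\quad
    \sum_i(1-s_i)^2=O(\delta^2N).
\]
Let $J$ be the isometry in a polar decomposition of $L$. Then $\int\|Lu-Ju\|^2\,d\sigma=N^{-1}\sum_i(1-s_i)^2=O(\delta^2)$, while $\int\|\Phi(u)-Lu\|^2\,d\sigma=e_0+e_2=O(\delta^2)$.
\end{proof}

\subsection{An invariant subspace}

Write $E=J\R^N$. We show that $G$ almost preserves $E$. The difficulty is that $G$ need not preserve $\sigma$, so it might move typical points to exceptional ones. However, it distorts the measure of small caps by a factor of only $\exp(O(\delta^3N))$, whereas the exceptional set has measure at most $\exp(-\delta^2N/16)$.

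\begin{lemma}\label{lem:almost}
For every $g\in G$ we have $\tr(P_E\,gP_Eg^{-1})\geq N-O(\delta^2N)$.
\end{lemma}

\begin{proof}
Define $\varphi\colon S\to S$ by $\varphi(u)=f(gy_u)$. It changes angles by at most $6\delta^4$. Given $w\in S$, the point $u_w=f(g^{-1}y_w)$ satisfies $d_Y(y_{u_w},g^{-1}y_w)\leq3\delta^4$, and hence $\angle(\varphi(u_w),w)\leq6\delta^4$. So every $u$ with $\angle(\varphi(u),w)\leq\delta$ lies within $\delta+12\delta^4$ of $u_w$.

Write $\beta(\theta)$ for the measure of a cap of angular radius $\theta$. It is proportional to $\int_0^\theta\sin^{N-2}t\,dt$, and so $\beta(a\theta)\leq a^N\beta(\theta)$ for $a\geq1$ and $a\theta\leq\pi$. Thus
\begin{equation}\label{eq:caps}
    \sigma\{u\mid\angle(\varphi(u),w)\leq\delta\}\leq\exp(12\delta^3N)\,\beta(\delta)
    \quad\text{for all }w\in S .
\end{equation}

The function $\psi(u)=\dist(\Phi(u),E)$ is $2$-Lipschitz, and its mean $M$ is $O(\delta)$ by Lemma~\ref{lem:average}. For $s\geq\delta$, let $A_s$ be the set of $u$ with $\psi(\varphi(u))\geq M+2\delta+s$. Every $w$ within $\delta$ of $\varphi(A_s)$ has $\psi(w)\geq M+s$. By Fubini's theorem, \eqref{eq:caps} and (L),
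\begin{align*}
    \sigma(A_s)\,\beta(\delta)
    &=\int_S\sigma\{u\in A_s\mid\angle(\varphi(u),w)\leq\delta\}\,d\sigma(w)\\
    &\leq\exp(-s^2N/16)\exp(12\delta^3N)\,\beta(\delta).
\end{align*}
As $\delta$ is small, this gives $\sigma(A_s)\leq\exp(-s^2N/32)$ for all $s\geq\delta$. Integrating this tail bound, we find
\[
    \int_S\psi(\varphi(u))^2\,d\sigma(u)=O(\delta^2+1/N)=O(\delta^2).
\]

By \eqref{eq:close} and the equivariance of $F$, both $g\Phi(u)$ and $\Phi(\varphi(u))$ are within $O(\delta^2)$ of $F(gy_u)$. Together with Lemma~\ref{lem:average}, this yields $\int\dist(gJu,E)^2\,d\sigma(u)=O(\delta^2)$. This integral equals $1-N^{-1}\tr(P_E\,gP_Eg^{-1})$.
\end{proof}

We now round $E$ to an invariant subspace by averaging, much as one corrects approximate representations in the Hilbert--Schmidt norm \cite{GH17}.

\begin{lemma}\label{lem:invariant}
There is a $G$-invariant subspace $W\leq H$ with
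\[
    \dim W=N+O(\delta^2N)\quad\text{and}\quad\tr\left(P_W(1-P_E)\right)=O(\delta^2N).
\]
\end{lemma}

\begin{proof}
The operator $T=|G|^{-1}\sum_ggP_Eg^{-1}$ is symmetric and commutes with $G$. Its eigenvalues $t_i$ lie in $[0,1]$ and sum to $N$. Any operator $B$ commuting with $G$ satisfies $\tr(BT)=\tr(BP_E)$. Taking $B=T$ and using Lemma~\ref{lem:almost}, we get $\tr T^2\geq N-O(\delta^2N)$, that is, $\sum_it_i(1-t_i)=O(\delta^2N)$. Hence
\[
    \sum_{t_i>1/2}(1-t_i)=O(\delta^2N)\quad\text{and}\quad\sum_{t_i\leq1/2}t_i=O(\delta^2N).
\]
Let $W$ be the sum of the eigenspaces with $t_i>1/2$. It is invariant, and $\dim W-N$ is the difference of these two sums. Taking $B=P_W$ shows that $\tr(P_W(1-P_E))$ is the first sum.
\end{proof}

In particular, part (2) of Proposition~\ref{prop:linear} holds.

\subsection{Points near a subspace}

It remains to prove part (3). The unit sphere of a proper subspace of $\R^N$ has measure zero, so Lemma~\ref{lem:average} does not apply to it directly. But a typical point of it is a multiple of the difference of two typical points of $S$.

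\begin{lemma}\label{lem:reflect}
Let $R\leq\R^N$ have dimension $q\geq1$, and let $w$ be a uniformly random unit vector of $R$. Then $\mathbf E\|\Phi(w)-Jw\|^2=O(\delta^2N/q)$.
\end{lemma}

\begin{proof}
Let $u$ be uniform in $S$, and write $P_Ru=\alpha w$ with $\alpha=\|P_Ru\|$. Then $w$ is uniform on the unit sphere of $R$ and independent of $\alpha$, and $\mathbf E\alpha^2=q/N$. The reflected point $u'=u-2\alpha w$ is also uniform in $S$. Expanding the square and using \eqref{eq:gram}, we have
\[
    \|\Phi(u)-\Phi(u')-2\alpha\Phi(w)\|^2=\|u-u'-2\alpha w\|^2+O(\delta^2)=O(\delta^2).
\]
Since $Ju-Ju'=2\alpha Jw$, it follows that
\[
    2\alpha\|\Phi(w)-Jw\|\leq\|\Phi(u)-Ju\|+\|\Phi(u')-Ju'\|+O(\delta).
\]
Square, take expectations, and apply Lemma~\ref{lem:average}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $U\leq W$ have dimension $q\leq N$. Choose a $q$-dimensional $R\leq\R^N$ such that $JR$ contains $P_EU$. The projections $P_{JR}$ and $P_E$ then agree on $U$. For a uniformly random unit vector $w\in R$, Lemma~\ref{lem:invariant} gives
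\[
    \mathbf E\dist(Jw,U)^2=\frac{q-\tr(P_UP_{JR})}q=\frac{\tr(P_U(1-P_E))}q=O(\delta^2N/q),
\]
because $P_U\leq P_W$. Combining this with Lemma~\ref{lem:reflect}, we find $w\in S$ with $\dist(\Phi(w),U)=O(\delta\sqrt{N/q})$. By \eqref{eq:close}, the point $z=y_w$ is as required.
\end{proof}

\subsection{Conclusion}\label{sub:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Put $N=n+1$ and $\delta=\max\{2\epsilon,N^{-2}\}^{1/4}$. The theorem is trivial when $\min\{n,1/\epsilon\}$ is bounded, so we may assume that $\delta$ is small. There is a $\delta^4$-isometry $Y\to S^n$, and $\delta^2N\geq1$. Let $F$ and $W$ be as in Proposition~\ref{prop:linear}.

Put $m=\dim W$ and $q=\lceil\delta m\rceil$. Since $\delta m\geq\sqrt N/2\geq1$, we have $\delta N/2\leq q\leq2\delta m\leq N$. The vector $v=P_WF(x)$ has norm at most $1$. Applying Theorem~\ref{thm:width} to the action of $G$ on $W$, we obtain a $q$-dimensional $U\leq W$ with
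\[
    \|P_UF(gx)\|=\|P_Ugv\|=O\left(1/\sqrt{\log(1/\delta)}\right)\quad\text{for all }g\in G .
\]
By Proposition~\ref{prop:linear}(3), some $z\in Y$ has $\dist(F(z),U)=O(\sqrt\delta)$. Hence, for all $g\in G$,
\begin{align*}
    \cos d_Y(z,gx)&\leq\langle F(z),F(gx)\rangle+\delta^4\\
    &\leq\|P_UF(gx)\|+\dist(F(z),U)+\delta^4=O\left(1/\sqrt{\log(1/\delta)}\right).
\end{align*}
The theorem follows, since $\pi/2-\theta\leq(\pi/2)\cos\theta$ for $0\leq\theta\leq\pi/2$, and since $\delta^{-4}\geq\frac12\min\{n,1/\epsilon\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose an integer $n_0\geq2$ such that the lower bound in Theorem~\ref{thm:orbit} is positive whenever $\min\{n,1/\epsilon\}\geq n_0$. Suppose that $n\geq n_0$, and that $X$ is finite and homogeneous with $d_\GH(X,S^n)<1/n_0$. The theorem, applied to the full isometry group of $X$, gives a point at positive distance from an orbit. This contradicts transitivity. So $\delta_n\geq1/n_0$ for all $n\geq n_0$. The finitely many remaining $\delta_n$ with $n\geq2$ are positive by \eqref{eq:gelander}.
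\end{proof}

\begin{remark}
Proposition~\ref{prop:linear}(3) is informative only when $q$ is much larger than $\delta^2N$. For fixed $\delta$, this is a fixed proportion of the dimension. So neither Green's theorem, where $q=1$, nor the theorem of Sah, Sawhney and Zhao could replace Theorem~\ref{thm:width} in the argument above.
\end{remark}

We have made no effort to optimize $c$, and our method is confined to small distortion. We do not know whether $\delta_n$ converges, or whether the elementary bound $\delta_n\leq\pi/4$ is asymptotically sharp.

\end{document}
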